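\documentclass[11pt]{article}

\usepackage[noline,ruled,noend,linesnumbered]{algorithm2e}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator*{\E}{E}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Est}{\textsc{Est}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}

\title{Upper and lower bounds for testing submodularity in $\ell_p$ distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every fixed $p\ge1$, the query complexity of $\epsilon$-testing submodularity of functions $f:\{0,1\}^n\to[0,1]$ in $\ell_p$ distance is exponential in a power of $1/\epsilon$, and that the power is less than $1$. We give a tester with $2^{\tilde O(1/\epsilon^{\gamma_p})}$ queries, where $\gamma_1=3/4$, $\gamma_2=4/5$, and $\gamma_p<1$ for all $p$. It is nonadaptive and also estimates the distance to submodularity. All earlier bounds independent of $n$ had an exponent of at least $2$ in place of $\gamma_p$. We also prove that $2^{\tilde\Omega(1/\epsilon^{1/4})}$ queries are necessary, even with adaptivity and two-sided error.

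The upper bound combines new approximation theorems for submodular functions with an implicit learning algorithm whose cost is governed by the covering number of the property. The same algorithm tests coverage functions with $\poly(1/\epsilon)$ queries, and lowers the bounds for XOS and self-bounding functions from doubly to singly exponential.
\end{abstract}

\section{Introduction}

A property tester queries an unknown function at a few points and decides whether the function has a given property or is $\epsilon$-far from having it~\cite{GGR98}. For functions $f:\{0,1\}^n\to[0,1]$, the $\ell_p$ testing model of Berman, Raskhodnikova, and Yaroslavtsev~\cite{BRY14} measures the distance to a property $\calP$ by $\dist_p(f,\calP)=\inf_{g\in\calP}\|f-g\|_p$. Blais and Bommireddi~\cite{BB17} showed that in this model, submodularity can be tested with a number of queries that depends on $\epsilon$ but not on $n$. Their bound is exponential in a power of $1/\epsilon$. We ask how far it can be reduced, and in particular whether it can be made polynomial.

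Throughout, $p\ge1$ is fixed, $0<\epsilon<\frac12$, and hidden constants may depend on $p$.

\subsection{Testing properties of valuation functions}

We use the following classes of valuation functions. A function $f:\{0,1\}^n\to[0,1]$ is
\begin{description}
\item[Submodular] if $f(x\wedge y)+f(x\vee y)\le f(x)+f(y)$ for all $x,y$;
\item[Coverage] if it is a nonnegative combination of functions $\mathrm{OR}_S(x)=\bigvee_{i\in S}x_i$;
\item[XOS] if it is a maximum of functions $\sum_i w_ix_i$ with all $w_i\ge0$;
\item[Self-bounding] if $\sum_i\max\{f(x)-f(x\oplus e_i),0\}\le f(x)$ for all $x$; and
\item[Subadditive] if $f(x\vee y)\le f(x)+f(y)$ for all $x,y$.
\end{description}
Additive functions $\sum_iw_ix_i$ and unit demand functions $\max_iw_ix_i$ are coverage functions. OXS and gross substitutes valuations are submodular~\cite{LLN06}.

In Hamming distance, Seshadhri and Vondr\'ak~\cite{SV14} tested submodularity with $(1/\epsilon)^{O(\sqrt n\log n)}$ queries, and Palit and Yoshida~\cite{PY26} recently proved that $2^{\Omega(\sqrt n)}$ queries are necessary. As the latter authors point out, their hard functions are exponentially close to submodular in every $\ell_p$ distance, so their theorem does not constrain $\ell_p$ testers.

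In $\ell_1$ distance, Feldman and Vondr\'ak~\cite{FV16} gave a tester with $\poly(1/\epsilon)\log n+2^{\tilde O(1/\epsilon)}$ queries. Their learning algorithm in~\cite{FV15} yields one with $2^{\tilde O(1/\epsilon^{4/5})}\log n$ queries for $p\le2$. The main theorem of~\cite{BB17} removes the dependence on $n$, using $2^{\tilde O(1/\epsilon^{\max\{2,p\}})}$ queries. Haris and Palit~\cite{HP26} extend that result to $k$-submodular functions and state a bound of $2^{\tilde O(1/\epsilon^2)}$ for each fixed $p$. Our first result improves on all of these bounds. Define
\[
\gamma_p=\frac{6p}{7p+1}\quad\text{for }1\le p\le2,
\qquad
\gamma_p=\frac{2p}{2p+1}\quad\text{for }p\ge2 .
\]

\begin{thm}\label{thm:upper}
The $\ell_p$ distance to submodularity can be estimated to within $\epsilon$ with $2^{\tilde O(1/\epsilon^{\gamma_p})}$ nonadaptive queries. In particular, this many queries suffice to $\epsilon$-test submodularity in the $\ell_p$ model. The same holds for every property that contains only submodular functions.
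\end{thm}

Our second result shows that an exponential dependence cannot be avoided. To our knowledge, no lower bound superpolynomial in $1/\epsilon$ was known in this model.

\begin{thm}\label{thm:lower}
For all sufficiently small $\epsilon$ and all $n\ge\epsilon^{-1/2}\log(1/\epsilon)$, every $\epsilon$-tester for submodularity in the $\ell_p$ model makes $2^{\Omega(\epsilon^{-1/4}/\log^{3/8}(1/\epsilon))}$ queries. This holds for adaptive testers with two-sided error.
\end{thm}

For coverage, additive, and unit demand functions, the testers of~\cite{BB17} make exponentially many queries in $1/\epsilon$. For XOS and self-bounding functions they make doubly exponentially many. We save one exponential in each case.

\begin{thm}\label{thm:others}
The $\ell_p$ distance to each of the following properties can be estimated to within $\epsilon$ nonadaptively:
\begin{itemize}
\item coverage, additive, and unit demand functions, with $\poly(1/\epsilon)$ queries;
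\item XOS functions, with $2^{O(1/\epsilon^{\max\{2,p\}})}$ queries; and
\item self-bounding functions, with $2^{\tilde O(1/\epsilon^{2p})}$ queries.
\end{itemize}
\end{thm}

\subsection{Testing real-valued functions by implicit learning}

Testing by implicit learning, due to Diakonikolas et al.~\cite{DLM07}, learns how a function depends on its important coordinates without locating them. The real-valued version in~\cite{BB17} tests every property whose members are close to $k$-juntas with $2^{O(k\log k)}/\epsilon^{10}$ queries. Submodular functions require $k=\Omega(1/\epsilon^2)$~\cite{FV16}, so a better bound must use more than the junta size. We use the number of juntas needed to approximate the property, counted up to renaming of variables (Definition~\ref{def:cover}).

\begin{thm}\label{thm:general}
If $\calP$ has an $\epsilon$-cover of arity $k$ and size $N$ in $\ell_p$, then $\dist_p(f,\calP)$ can be estimated to within $2\epsilon$ with $\poly(k/\epsilon)\cdot\log(2N)\log\log(4N)$ nonadaptive queries.
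\end{thm}

Taking all discretized functions of $k$ variables as the cover gives $2^k\poly(k/\epsilon)$ queries for any property whose members are $\epsilon$-close to $k$-juntas. For Boolean functions, De, Mossel, and Neeman~\cite{DMN19} obtained this bound for tolerant junta testing by simulating oracles for the influential coordinates; see also~\cite{ITW21,NP24}. Our algorithm builds on that idea and on the sample extractors of~\cite{DLM07,CGM11}.

Small covers for submodular functions come from the next theorem. We write $[Q]$ for the function $Q$ clipped to the interval $[0,1]$.

\begin{thm}\label{thm:structure}
Let $f:\{0,1\}^n\to[0,1]$ be submodular.
\begin{enumerate}
\item[(i)] $f$ is $\epsilon$-close in $\ell_2$ to a submodular function of at most $16/\epsilon^2$ variables.
\item[(ii)] There is a polynomial $Q$ of degree $O(\epsilon^{-\gamma_p}\log^3(1/\epsilon))$ in $O(\epsilon^{-\max\{2,p\}})$ variables with $\|Q\|_2\le1$ and $\|f-[Q]\|_p\le\epsilon$. If $p\le2$, then also $\|f-Q\|_p\le\epsilon$.
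\end{enumerate}
\end{thm}

Part (i) removes the factor $\log(1/\epsilon)$ from the junta theorem of Feldman and Vondr\'ak~\cite{FV16}, and so matches their lower bound. The case $p=2$ of part (ii) is due to the same authors~\cite{FV15}, who also show that the exponent $4/5$ is optimal there. For every other $p$, our exponent is smaller than the exponent $\frac25\max\{2,p\}$ that follows from their result.

\subsection{Overview of the proofs}

\paragraph{The algorithm.}
We round $f$ to a few values and measure a set of coordinates by its noisy influence on the level sets of the rounded function. These influences have bounded sum for every $f$. A random partition of $[n]$ therefore isolates the influential coordinates, and further influence estimates reveal their values on random inputs. Replacing the other coordinates by fresh random bits barely changes the distance from $f$ to any $k$-junta. One sample of size about $\log N$ then serves the whole cover.

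\paragraph{The approximation theorem.}
The starting point is the inequality $\sum_i\|D_if\|_q\le4q$ for the derivatives of a submodular function. It is a moment form of the boosting argument used in~\cite{GV06,FV16,FV15}. As in~\cite{FV15}, we split the coordinates by the size of their derivatives and study second derivatives. The gain for $p<2$ comes from a second-order smoothing operator. It lets us bound the interactions among large coordinates in $\ell_1$, and all other interactions in $\ell_2$.

\paragraph{The lower bound.}
We build a function with one special square direction, whose inequality holds at a point exactly when a sum of $r$ table entries is at most $r/2$. Each entry appears as a marginal value that ignores half of a set of control coordinates. A nearby submodular function must roughly inherit these marginals even at exceptional points, because those points are sandwiched between typical ones. With independent tables the sum is never large. With tables that are hidden shifts of one another, it equals $r$ on an exponentially sparse set.

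Two special coordinates are also used in~\cite{SV14,PY26}. Our construction further shares with~\cite{PY26} the use of parities of about $\sqrt n$ blocks to hide sparse violations. The chain of $r$ marginals and the shifted tables are different, and they are what makes the violations large enough to be felt in $\ell_1$.

\subsection{Discussion and open problems}

We do not determine the optimal exponent: it lies between $1/4$ and $\gamma_p$. For $p=2$, learning submodular functions requires $2^{\Omega(1/\epsilon^{4/5})}$ queries~\cite{FV15}, so a better tester would have to be cheaper than learning. Our bounds concern queries only. The algorithm searches its cover exhaustively, and we make no claim about running time.

Our results bear on two earlier questions. Blais and Bommireddi ask whether subadditivity is testable with a number of queries independent of $n$. Proposition~\ref{prop:subadditive} shows that it is not. Palit and Yoshida ask whether submodularity can be tested efficiently in Hamming distance when the range has size $\poly(n)$. Remark~\ref{rem:hamming} rules out $\poly(n/\epsilon)$ queries, but does not settle the case of constant $\epsilon$.

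\section{Preliminaries}

Let $\calF_n$ be the set of functions $\{0,1\}^n\to[0,1]$. Norms and expectations refer to the uniform distribution unless stated otherwise, and logarithms are in base $2$. We write $\chi_S(x)=\prod_{i\in S}(2x_i-1)$ and $f=\sum_S\hat f(S)\chi_S$. The noise operator $T_\rho$ multiplies $\chi_S$ by $\rho^{|S|}$. For $0\le\rho\le1$ it is a contraction in every $\ell_q$; see~\cite{ODo14}.

\subsection{Property testing}

A \emph{property} is a nonempty subset of $\calF_n$ closed under permutations of the coordinates. An \emph{$\epsilon$-tester} accepts its members and rejects functions at distance at least $\epsilon$, each with probability at least $2/3$. Estimators must also succeed with probability $2/3$. An estimator with error $\epsilon/3$ gives an $\epsilon$-tester.

For $f,g\in\calF_n$ we have
\begin{equation}\label{eq:norms}
\|f-g\|_p\le\|f-g\|_2^{\min\{1,2/p\}}
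\qquad\text{and}\qquad
\|f-g\|_p\le\|f-g\|_1^{1/p}.
\end{equation}

\begin{fact}\label{fact:trunc}
If $1\le s\le t\le q$ and $\|h\|_q\le b$, then $\|h\|_t^t\le(2b)^{t-s}\|h\|_s^s+2^{t-q}b^t$.
\end{fact}

\begin{proof}
We may assume $b>0$. Use $|h|^t\le(2b)^{t-s}|h|^s$ where $|h|\le2b$, and $|h|^t\le(2b)^{t-q}|h|^q$ elsewhere.
\end{proof}

\subsection{Juntas and covers}

For $J\subseteq[n]$, let $f_J=\sum_{S\subseteq J}\hat f(S)\chi_S$ be the average of $f$ over the coordinates outside $J$. For $h\in\calF_k$ and an injection $\pi:[k]\to[n]$, let $h_\pi(x)=h(x_{\pi(1)},\dots,x_{\pi(k)})$.

\begin{defn}\label{def:cover}
Let $1\le k\le n$. A set $\calH\subseteq\calF_k$ is an \emph{$\epsilon$-cover of $\calP$ of arity $k$} if for every $g\in\calP$ there are $h\in\calH$ and an injection $\pi$ with $\|g-h_\pi\|_p\le\epsilon$.
\end{defn}

\begin{prop}\label{prop:cover}
Suppose every $g\in\calP$ satisfies $\|g-[Q]\|_p\le\epsilon$ for some polynomial $Q$ of degree at most $d$ in at most $k$ variables with $\|Q\|_1\le2$. Let $D=(k+1)^d$. Then $\calP$ has a $2\epsilon$-cover of arity $\min\{k,n\}$ and size at most $(5D/\epsilon)^D$.
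\end{prop}

\begin{proof}
Such a polynomial has at most $D$ Fourier coefficients, each in $[-2,2]$. Rounding them toward zero to multiples of $\epsilon/D$ changes $Q$, and hence $[Q]$, by at most $\epsilon$ at every point.
\end{proof}

\subsection{Derivatives}

Let $D_if(x)=f(x^{i\to1})-f(x^{i\to0})$, and $D_{ij}=D_iD_j$ for $i\ne j$. Thus $D_i\chi_S=2\chi_{S\setminus\{i\}}$ if $i\in S$, and $D_i\chi_S=0$ otherwise. A function is submodular if and only if every $D_if$ is nonincreasing, or equivalently $D_{ij}f\le0$ for all $i\neq j$. If $f$ is submodular, so are $f_J$ and $x\mapsto f(\one-x)$.

\section{Testing by implicit learning}

We prove Theorem~\ref{thm:general} by analyzing Algorithm~\ref{alg:main}. Let $\calH$ be the given cover. Delete each $h$ with $\dist_p(h_\pi,\calP)>\epsilon$; this condition does not depend on $\pi$, and what remains is still a cover. The parameters are
\begin{gather*}
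\beta=\frac{\epsilon^p}{3},\qquad \eta=\frac\beta p,\qquad M=\Big\lfloor\frac1\eta\Big\rfloor+1,\qquad \rho=\frac k{k+1},\qquad \tau=\frac{\beta^2}{ekM},\\
\theta=\frac{\tau^2}{10^4k},\qquad B=\Big\lceil\frac{100k^2}{\theta^2}\Big\rceil,\qquad q=\Big\lceil\beta^{-2}\ln\big(200N(B+1)^k\big)\Big\rceil .
\end{gather*}

Let $\tilde f=\eta\lfloor f/\eta\rfloor$, which takes at most $M$ values. Let $\phi_v$ be the indicator of $\tilde f=v$, and put $w(S)=\sum_v\hat\phi_v(S)^2$, so that $\sum_Sw(S)=1$. The \emph{noisy influence} of $A\subseteq[n]$ is
\[
\nu(A)=\sum_{S:\,S\cap A\ne\emptyset}\rho^{|S|}w(S).
\]
This set function is monotone and subadditive. Since $s\rho^s\le\sum_{j\ge1}\rho^j=k$ for all $s$, we have
\begin{equation}\label{eq:total}
\sum_{i\in[n]}\nu(i)\le k .
\end{equation}

To estimate $\nu(A)$, draw $x$ uniformly. Obtain $y$ from $x$ by resampling each coordinate with probability $1-\rho$, and obtain $y'$ from $y$ by resampling all of $A$. Then
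\[
\nu(A)=\Pr[\tilde f(x)=\tilde f(y)]-\Pr[\tilde f(x)=\tilde f(y')].
\]
Let $\Est(A)$ be the empirical value of this difference over $O(\tau^{-2}\log(qB))$ trials. By Hoeffding's inequality, it is within $\tau/10$ of $\nu(A)$ except with probability $1/(100(q+1)B)$. Note that $\Est(\emptyset)=0$.

Given $L\subseteq[B]$, a \emph{placement} is a map $\sigma:[k]\to L\cup\{*\}$ that takes each value in $L$ at most once and takes the value $*$ at most $n-|L|$ times.

\begin{algorithm}[t]
Assign each $i\in[n]$ independently and uniformly to one of the buckets $I_1,\dots,I_B$\;
$L\gets\{b\in[B]:\Est(I_b)\ge0.8\tau\}$\;
Draw $x^{(1)},\dots,x^{(q)}\in\{0,1\}^n$ and $z^{(1)},\dots,z^{(q)}\in\{0,1\}^k$ uniformly; query each $f(x^{(t)})$\;
\For{each $t\in[q]$ and $b\in[B]$}{
 $\bar x^{(t)}_b\gets\one\big[\Est(\{i\in I_b:x^{(t)}_i=1\})\ge\tau/3\big]$\;
}
\For{each $h\in\calH$ and each placement $\sigma$}{
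 For $t\in[q]$ and $l\in[k]$, set $y^{(t)}_l\gets\bar x^{(t)}_{\sigma(l)}$ if $\sigma(l)\in L$, and $y^{(t)}_l\gets z^{(t)}_l$ otherwise\;
 $\mathrm{err}(h,\sigma)\gets\frac1q\sum_t|\tilde f(x^{(t)})-h(y^{(t)})|^p$\;
}
Return $\big(\min_{h,\sigma}\mathrm{err}(h,\sigma)\big)^{1/p}$\;
\caption{\textsc{Cover Distance Estimator}$(\calH,\epsilon)$}\label{alg:main}
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:general}}

For $b\in L$, let $i_b$ be a coordinate of $I_b$ with the largest noisy influence, and let $J=\{i_b:b\in L\}$. This set is determined by Steps 1 and 2, although the algorithm does not know it. We need two lemmas. The first says that the algorithm reads the influential coordinates correctly.

\begin{lemma}\label{lem:read}
With probability at least $0.95$, the set $J$ contains every $i$ with $\nu(i)\ge\tau$, and $\bar x^{(t)}_b=x^{(t)}_{i_b}$ for all $t\in[q]$ and $b\in L$.
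\end{lemma}

The second says that the remaining coordinates can be replaced by fresh bits.

\begin{lemma}\label{lem:resample}
Suppose $J$ contains every $i$ with $\nu(i)\ge\tau$. Fix $h\in\calF_k$ and an injection $\pi$. For independent uniform $x$ and $z$, let $y_l=x_{\pi(l)}$ if $\pi(l)\in J$, and $y_l=z_l$ otherwise. Then
\[
\Big|\E|\tilde f(x)-h(y)|^p-\|\tilde f-h_\pi\|_p^p\Big|\le\beta .
\]
\end{lemma}

Let $\Delta=\min_{h,\pi}\|f-h_\pi\|_p$, where $h$ ranges over $\calH$. Every member of $\calP$ is within $\epsilon$ of some $h_\pi$, and every $h_\pi$ is within $\epsilon$ of $\calP$. Hence $|\Delta-\dist_p(f,\calP)|\le\epsilon$.

An injection $\pi$ induces the placement with $\sigma(l)=b$ if $\pi(l)=i_b$ and $\sigma(l)=*$ if $\pi(l)\notin J$. Every placement arises in this way. Condition on Steps 1 and 2, and let $\mathrm{err}^*(h,\sigma)$ be $\mathrm{err}(h,\sigma)$ computed with the true bits $x^{(t)}_{i_b}$. It is an average of $q$ independent variables in $[0,1]$. By Hoeffding's inequality and a union bound over at most $N(B+1)^k$ pairs, with probability at least $0.99$ all these averages are within $\beta$ of their means.

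Suppose that this event and the event of Lemma~\ref{lem:read} both occur. Then $\mathrm{err}=\mathrm{err}^*$. Replacing $\tilde f$ by $f$ changes the $p$th power of a distance by at most $p\eta=\beta$. With Lemma~\ref{lem:resample}, this gives
\[
\big|\mathrm{err}(h,\sigma)-\|f-h_\pi\|_p^p\big|\le3\beta=\epsilon^p
\]
whenever $\pi$ induces $\sigma$. Since $|a^{1/p}-b^{1/p}|\le|a-b|^{1/p}$ for $a,b\geq 0$, the output is within $\epsilon$ of $\Delta$.

No query depends on an earlier answer, because Step 5 is run for every bucket. The number of queries is $O(qB\tau^{-2}\log(qB))$, which is within the claimed bound. \qed

\subsection{Proof of Lemma~\ref{lem:read}}

Call $i$ \emph{heavy} if $\nu(i)\ge\theta$. By~\eqref{eq:total} there are at most $k/\theta$ heavy coordinates, so two of them share a bucket with probability at most $0.01$. Let $Z_b$ be the sum of $\nu(i)$ over the non-heavy coordinates of $I_b$. Then $\E Z_b^2\le k\theta/B+k^2/B^2$, and so
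\[
\Pr[\exists b:Z_b>\tau/10]\le\frac{100}{\tau^2}\Big(k\theta+\frac{k^2}B\Big)\le0.02 .
\]
Some call to $\Est$ has error more than $\tau/10$ with probability at most $0.01$. Assume that none of these three events occurs.

If $\nu(i)\ge\tau$, then the bucket $I_b$ containing $i$ has estimate at least $0.9\tau$. Thus $b\in L$, and $i=i_b$ because $i$ is the only heavy coordinate of $I_b$.

Now take any $b\in L$. We have $\nu(I_b)\ge0.7\tau$ and $Z_b\le0.1\tau$. So $i_b$ is heavy, $\nu(i_b)\ge0.6\tau$, and $\nu(I_b\setminus\{i_b\})\le0.1\tau$. The estimate in Step 5 is therefore at least $0.5\tau$ if $x^{(t)}_{i_b}=1$, and at most $0.2\tau$ otherwise. \qed

\subsection{Proof of Lemma~\ref{lem:resample}}

Let $K=\pi([k])$ and $G_v=|v-h_\pi|^p$. Each $G_v$ takes values in $[0,1]$ and depends only on the coordinates in $K$. The two quantities being compared are $\sum_v\E[\phi_v\,(G_v)_J]$ and $\sum_v\E[\phi_vG_v]$. By Cauchy--Schwarz, they differ by
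\[
\Big|\sum_v\sum_{S\subseteq K,\ S\not\subseteq J}\hat\phi_v(S)\hat G_v(S)\Big|
\le\Big(M\sum_{S\subseteq K,\ S\not\subseteq J}w(S)\Big)^{1/2}
\le\big(M\rho^{-k}\nu(K\setminus J)\big)^{1/2}.
\]
Since $\rho^{-k}\le e$ and $\nu(K\setminus J)\le k\tau$, this is at most $\beta$. \qed

\section{Approximating submodular functions}

\subsection{Proof of Theorem~\ref{thm:structure}}

The proof rests on two lemmas. The first bounds the derivatives.

\begin{lemma}\label{lem:moments}
If $f\in\calF_n$ is submodular, then $\sum_i\|D_if\|_q\le4q$ for every integer $q\ge1$.
\end{lemma}

The second bounds the error of smoothing. For $0<\delta\le\frac12$, let $R_\delta$ be the operator that multiplies $\chi_S$ by $r_\delta(|S|)$, where $r_\delta(s)=\Pr[\Bin(s,\delta)\ge2]$.

\begin{lemma}\label{lem:smooth}
If $f\in\calF_n$ is submodular, then $\|R_\delta f\|_p=O(\delta^{1/\gamma_p}\log^2(1/\delta))$.
\end{lemma}

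For part (i) of the theorem, let $J=\{i:\|D_if\|_2>\epsilon^2/2\}$. Lemma~\ref{lem:moments} with $q=2$ gives $|J|\le16/\epsilon^2$ and
\[
\|f-f_J\|_2^2\le\frac14\sum_{i\notin J}\|D_if\|_2^2\le\frac14\cdot\frac{\epsilon^2}2\cdot8=\epsilon^2 .
\]

For part (ii), let $\eta=(\epsilon/3)^{\max\{1,p/2\}}$. By part (i) and~\eqref{eq:norms}, $f$ is within $\epsilon/3$ in $\ell_p$ of a submodular $g\in\calF_n$ that depends on at most $16/\eta^2$ variables. By Lemma~\ref{lem:smooth}, some $\delta=\Theta((\epsilon/\log^2(1/\epsilon))^{\gamma_p})$ satisfies $\|R_\delta g\|_p\le\epsilon/3$. The function $g'=g-R_\delta g$ has Fourier coefficients $(1-r_\delta(|S|))\hat g(S)$, and
\[
1-r_\delta(s)\le2\E\big[2^{-\Bin(s,\delta)}\big]\le2e^{-\delta s/2}.
\]
Let $Q$ be the part of $g'$ of degree at most $\lceil(2/\delta)\ln(2/\eta)\rceil$. Then $\|Q\|_2\le1$ and $\|g'-Q\|_2\le\eta$. Clipping does not increase distances, so~\eqref{eq:norms} gives
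\[
\|f-[Q]\|_p\le\|f-g\|_p+\|g-[g']\|_p+\|[g']-[Q]\|_p\le\epsilon .
\]
For $p\le2$ the same estimate holds without clipping. \qed

\subsection{Proof of Lemma~\ref{lem:moments}}

Let $h_i=\max\{D_if,0\}$. This function is nonincreasing and does not depend on $x_i$. Let $\mu$ be the product distribution in which each bit is $1$ with probability $\sigma=1-2^{-1/q}\ge1/(2q)$. The bitwise OR $x$ of $q$ independent samples $x^{(1)},\dots,x^{(q)}$ from $\mu$ is uniform, and $h_i(x)^q\le\prod_lh_i(x^{(l)})$. Taking expectations gives $\|h_i\|_q\le\E_\mu h_i$.

Fix any $x$ and let $A=\{i:x_i=1,\ D_if(x)>0\}$. Set the coordinates in $A$ to $0$, and then restore them one at a time. By submodularity, restoring $i$ increases $f$ by at least $D_if(x)$. Hence $\sum_ix_ih_i(x)\le1$. Averaging over $\mu$ gives $\sigma\sum_i\E_\mu h_i\le1$, and so $\sum_i\|h_i\|_q\le2q$.

The same argument applied to $f(\one-x)$ bounds the negative parts of the derivatives. \qed

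\subsection{Proof of Lemma~\ref{lem:smooth}}

Let $q=\lceil p+\log(1/\delta)\rceil$, so that $q\ge\max\{2,p\}$ and $2^{-q}\le\delta$. Put $a_i=\|D_if\|_q$. Then $\sum_ia_i\le4q$ and $\|D_{ij}f\|_q\le2\min\{a_i,a_j\}$. Since $D_{ij}f\le0$, we have $\|D_{ij}f\|_1=2|\widehat{D_if}(\{j\})|$. By Cauchy--Schwarz and Parseval's identity, every nonnegative vector $c$ satisfies
\begin{equation}\label{eq:sqrt}
\sum_{j\ne i}c_j\|D_{ij}f\|_1\le2a_i\Big(\sum_jc_j^2\Big)^{1/2}.
\end{equation}

\paragraph{A decomposition.}
The identity $r_\delta(s)=\int_0^\delta s(s-1)t(1-t)^{s-2}\,dt$ gives
\[
R_\delta f=\frac14\sum_{i\ne j}\int_0^\delta t\,\chi_{\{i,j\}}\,T_{1-t}D_{ij}f\,dt ,
\]
where the sum is over ordered pairs. For a parameter $\alpha\in[\delta^2,1]$, let $H=\{i:a_i>\alpha\}$, so that $|H|\le4q/\alpha$. Call a pair \emph{large} if both of its elements are in $H$, and \emph{small} otherwise. Write $R_\delta f=U+V$, where $U$ collects the large pairs and $V$ the small ones.

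We bound $U$ by the triangle inequality, using~\eqref{eq:sqrt} with $c=\one_H$ for the $\ell_1$ norm:
\begin{equation}\label{eq:U}
\|U\|_1\le\delta^2q\sqrt{|H|}=O(q^2\delta^2\alpha^{-1/2}),
\qquad
\|U\|_q\le\delta^2q|H|=O(q^2\delta^2\alpha^{-1}).
\end{equation}

To bound $V$, let $\lambda(S)$ be the number of small ordered pairs in $S$. For $s=|S|\ge2$ we have $\hat V(S)=\hat f(S)\,r_\delta(s)\lambda(S)/(s(s-1))$. The factor multiplying $\hat f(S)$ lies in $[0,1]$. It is also at most $\delta^2\lambda(S)/2$, because $r_\delta(s)\le\binom s2\delta^2$. Therefore
\[
\|V\|_2^2\le\frac{\delta^2}2\sum_S\lambda(S)\hat f(S)^2
=\frac{\delta^2}{32}\sum_{(i,j)\text{ small}}\|D_{ij}f\|_2^2
\le\frac{\delta^2}{16}\sum_i\sum_{j\notin H\cup\{i\}}\|D_{ij}f\|_2^2 .
\]
Fact~\ref{fact:trunc} gives $\|D_{ij}f\|_2^2\le4a_j\|D_{ij}f\|_1+2^{4-q}a_ia_j$. Apply~\eqref{eq:sqrt} with $c_j=a_j\one[j\notin H]$, for which $\sum_jc_j^2\le4q\alpha$. The double sum is then $O(q^{3/2}\sqrt\alpha+q^22^{-q})=O(q^2\sqrt\alpha)$. Thus
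\begin{equation}\label{eq:V}
\|V\|_2=O(q\,\delta\,\alpha^{1/4}).
\end{equation}

\paragraph{Three norms.}
Taking $\alpha=\delta^{4/3}$ in~\eqref{eq:U} and~\eqref{eq:V} gives
\begin{equation}\label{eq:l1}
\|R_\delta f\|_1=O(q^2\delta^{4/3}).
\end{equation}
Taking $\alpha=\delta$ gives $\|U\|_1=O(q^2\delta^{3/2})$ and $\|U\|_q=O(q^2\delta)$. Fact~\ref{fact:trunc} then yields $\|U\|_2^2=O(q^4\delta^{5/2})$, and with~\eqref{eq:V} we obtain
\begin{equation}\label{eq:l2}
\|R_\delta f\|_2=O(q^2\delta^{5/4}).
\end{equation}
Finally, $r_\delta(s)=\int_0^\delta s(1-t)^{s-1}dt-\delta s(1-\delta)^{s-1}$, so
\[
R_\delta f=\frac12\sum_i\chi_{\{i\}}\Big(\int_0^\delta T_{1-t}D_if\,dt-\delta\,T_{1-\delta}D_if\Big)
\qquad\text{and}\qquad
\|R_\delta f\|_q\le4q\delta .
\]

\paragraph{Interpolation.}
For $1\le p\le2$, H\"older's inequality with~\eqref{eq:l1} and~\eqref{eq:l2} gives
\[
\|R_\delta f\|_p^p\le\|R_\delta f\|_1^{2-p}\|R_\delta f\|_2^{2(p-1)}=O(q^{2p}\delta^{(7p+1)/6}).
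\]
For $p\ge2$, Fact~\ref{fact:trunc} with~\eqref{eq:l2} and the $\ell_q$ bound gives
\[
\|R_\delta f\|_p^p\le(8q\delta)^{p-2}\cdot O(q^4\delta^{5/2})+2^{p-q}(4q\delta)^p=O(q^{2p}\delta^{p+1/2}).
\]
In both cases the exponent of $\delta$ is $p/\gamma_p$. \qed

\section{The lower bound}

Let $r$ be a sufficiently large power of $2$. Fix words $w_1,\dots,w_r\in\{0,1\}^r$ at pairwise Hamming distance $r/2$, such as the words of the Hadamard code. Our functions are specified by a list $\xi$ of tables $\xi_1,\dots,\xi_r:\{0,1\}^r\to\{0,1\}$, drawn from one of two distributions.
\begin{description}
\item[Yes.] All entries are independent, and each equals $1$ with probability $2^{-7}$.
\item[No.] Draw one table $\zeta$ with such entries and a uniform $s\in\{0,1\}^r$. Set $\xi_j(v)=\zeta(v\oplus(w_j\wedge s))$.
\end{description}

Put $m=r\log r$, $K=rm$, and $A=2\lceil\sqrt K\rceil$. The function $F=F_\xi$ has $n_0=2+r^2+2K$ variables: two bits $a$ and $b$, a string $x\in\{0,1\}^{r^2}$, and a string $y\in\{0,1\}^{2K}$. The \emph{level} of $x$ is $t(x)=|x|-r^2/2$.

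The coordinates of $y$ are divided into $2r$ blocks $I_{i,0},I_{i,1}$, for $i\in[r]$, each of size $m$. Table $j$ reads the $r$ blocks $I_{i,w_{j,i}}$. Let $Y_j$ be their union, let $v_j(y)\in\{0,1\}^r$ list the parities of $y$ on them, and let $\ell_j(y)=|y_{Y_j}|-K/2$. Define
\begin{align*}
c_j(y)&=\xi_j(v_j(y))\cdot\one[\,|\ell_j(y)|\le A\,],\\
\omega_j(y)&=\max\{-A-1,\min\{\ell_j(y),A+1\}\},\\
h_j(a,b,y)&=ab\,c_j(y)-(a+b)\,\omega_j(y).
\end{align*}
These three functions depend on $y$ only through $y_{Y_j}$. Let $\Phi_B(t)=\sum_{u=-B}^B\max\{t-u,0\}$. Its second difference at an integer $t$ is $\Phi_B(t+1)-2\Phi_B(t)+\Phi_B(t-1)=\one[|t|\le B]$. Finally, set
\begin{multline*}
F(a,b,x,y)=\sum_{j=1}^r\one[t(x)\ge j]\,h_j(a,b,y)-\frac r2\,ab\\
-(A+2)(a+b)|x|-(4A+6)\,\Phi_r(t(x))-4\sum_{j=1}^r\Phi_{A+1}(\ell_j(y)).
\end{multline*}
The function $F$ is integer-valued and $|F|=O(Ar^3+rAK)$. Fix an integer $W=\Theta(r^4\log^{3/2}r)$ with $|F|\le W$ for all $\xi$.

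\subsection{Proof of Theorem~\ref{thm:lower}}

We use three lemmas, in which $o(1)$ refers to $r\to\infty$.

\begin{lemma}\label{lem:yes}
In the Yes distribution, $F$ is submodular with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:no}
There is an absolute constant $c>0$ such that, in the No distribution, with probability $1-o(1)$ every submodular $G$ with $|G|\le W$ satisfies $\|F-G\|_1\ge c$.
\end{lemma}

\begin{lemma}\label{lem:hide}
If an algorithm adaptively reads at most $T$ table entries, its acceptance probabilities under the two distributions differ by at most $T^22^{-r/2}$.
\end{lemma}

Given a small $\epsilon$, let $r$ be the largest power of $2$ with $c/(2W)\ge\epsilon$. Then $r=\Theta(\epsilon^{-1/4}/\log^{3/8}(1/\epsilon))$ and $n_0=O(r^2\log r)\le n$. Let $f=(F+W)/(2W)$, padded with irrelevant variables. Padding does not reduce the distance to submodularity, because averaging over the added variables preserves submodularity and contracts the $\ell_1$ norm.

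With probability $1-o(1)$, the function $f$ is submodular in the Yes case, and $\epsilon$-far from submodular in $\ell_1$, hence in $\ell_p$, in the No case. An $\epsilon$-tester therefore distinguishes the two distributions with advantage $\frac13-o(1)$. One query to $f$ can be answered by reading $r$ table entries. By Lemma~\ref{lem:hide}, the tester makes more than $2^{r/4}/(4r)$ queries. \qed

\subsection{Proof of Lemma~\ref{lem:yes}}

Fix the parities of all $2r$ blocks. The $r$ entries $\xi_j(v_j(y))$ are independent, so their sum exceeds $r/2$ with probability at most $2^r2^{-7r/2}$. There are $2^{2r}$ parity vectors. Hence, except with probability $2^{-r/2}$, we have $\sum_jc_j(y)\le r/2$ for all $y$. Assume that this holds.

For every coordinate $e$ of $y$,
\begin{equation}\label{eq:dominate}
|D_ec_j|\le D_e\omega_j .
\end{equation}
Indeed, $\omega_j$ is nondecreasing. If $c_j$ changes along an edge, then $|\ell_j|\le A$ at one endpoint, so $\omega_j$ increases by $1$ along that edge.

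Put $h_j=0$ for $j\notin[r]$. We check that each mixed derivative of $F$ is nonpositive. The variables $a$ and $b$ play symmetric roles.
\begin{itemize}
\item \emph{$a$ and $b$.} The derivative is $\sum_{j=1}^r\one[t(x)\ge j]c_j(y)-r/2\le0$.
\item \emph{$a$ and $y_e$.} The derivative is a sum of terms $bD_ec_j-D_e\omega_j$, each nonpositive by~\eqref{eq:dominate}.
\item \emph{$a$ and $x_i$.} Let $j$ be the level when $x_i=1$. The derivative is $D_ah_j-(A+2)$. For $j\in[r]$ we have $D_ah_j=bc_j-\omega_j\le A+2$.
\item \emph{$x_i$ and $y_e$.} With $j$ as above, the derivative is $D_eh_j$. For $j\in[r]$ this equals $abD_ec_j-(a+b)D_e\omega_j$, which is nonpositive by~\eqref{eq:dominate}.
\item \emph{Two coordinates of $x$.} Let $t$ be the level when exactly one of them is $1$. The derivative is $h_{t+1}-h_t-(4A+6)\one[|t|\le r]$. The difference $h_{t+1}-h_t$ vanishes unless $0\le t\le r$, and $|h_j|\le2A+3$ for all $j$.
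\item \emph{$y_e$ and $y_{e'}$.} Only indices $j$ with $e,e'\in Y_j$ contribute. Let $\ell$ be the value of $\ell_j$ when exactly one of the two bits is $1$. If $|\ell|\ge A+2$, then $h_j$ is constant on the square. Otherwise $|D_{ee'}h_j|\le|D_{ee'}c_j|+2|D_{ee'}\omega_j|\le4$, and the term $-4\Phi_{A+1}(\ell_j)$ contributes $-4$. \qed
\end{itemize}

\subsection{Proof of Lemma~\ref{lem:no}}

By Chebyshev's inequality, $\zeta$ has at least $2^{r-8}$ ones with probability $1-o(1)$. Fix such a $\zeta$ and any $s$. We construct a random linear functional that is nonpositive on all submodular functions and large on $F$.

\paragraph{A hidden point.}
Draw $v$ uniformly from $\zeta^{-1}(1)$. Give block $I_{i,0}$ the target parity $v_i$, and block $I_{i,1}$ the target parity $v_i\oplus s_i$. Independently for each block, draw a uniform string and a uniform position. Setting the chosen positions to $0$ gives a string $y^-$, and setting them to $1$ gives $y^+$. On each block exactly one of $y^-$ and $y^+$ has the target parity; let $z$ agree with that one. Thus $y^-\le z\le y^+$.

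On a single block, the densities of $y^+$ and $y^-$ at a string $u$, relative to the uniform distribution, are $2|u|/m$ and $2(m-|u|)/m$. They sum to $2$. So, given $v$, the blocks of $z$ are independent and each is uniform among the strings of its target parity.

For every $j$ we have $v_j(z)=v\oplus(w_j\wedge s)$, and hence $\xi_j(v_j(z))=\zeta(v)=1$. Given $v$, the bits of $z$ are uniform and pairwise independent, so $\ell_j(z)$ has mean $0$ and variance $K/4$. Chebyshev's inequality gives
\begin{equation}\label{eq:window}
\Pr[c_j(z)=1]\ge\tfrac{15}{16}.
\end{equation}

\paragraph{The functional.}
For $j\in[r]$, let $y_j^\pm$ agree with $z$ on $Y_j$ and with $y^\pm$ elsewhere. Then $y_j^-\le z\le y_j^+$. Independently, draw a uniformly random chain $x^0<x^1<\dots<x^r$ with $t(x^j)=j$. For a function $G$, put $\Delta_jG(a,b,y)=G(a,b,x^j,y)-G(a,b,x^{j-1},y)$. Telescoping along the chain gives
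\begin{equation}\label{eq:telescope}
D_{ab}G(x^r,z)=D_aG(1,x^0,z)-D_aG(0,x^0,z)+\sum_{j=1}^r\sum_{a,b\in\{0,1\}}(-1)^{a+b}\Delta_jG(a,b,z),
\end{equation}
where the first argument of $D_aG$ is the value of $b$. We define $\Gamma(G)$ by moving $z$ up in the terms with a plus sign and down in the terms with a minus sign:
\begin{multline*}
\Gamma(G)=D_aG(1,x^0,y^+)-D_aG(0,x^0,y^-)\\
+\sum_{j=1}^r\Big(\Delta_jG(0,0,y_j^+)+\Delta_jG(1,1,y_j^+)-\Delta_jG(0,1,y_j^-)-\Delta_jG(1,0,y_j^-)\Big).
\end{multline*}

If $G$ is submodular, then $D_aG$ and $\Delta_jG$ are nonincreasing in $y$. Comparison with~\eqref{eq:telescope} gives $\Gamma(G)\le D_{ab}G(x^r,z)\le0$.

For $F$, the moves change nothing. The derivative $D_aF$ does not depend on $y$ at level $0$, and $\Delta_jF$ depends on $y$ only through $y_{Y_j}$. Hence $\Gamma(F)=D_{ab}F(x^r,z)=\sum_jc_j(z)-r/2$. By~\eqref{eq:window}, every submodular $G$ satisfies
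\begin{equation}\label{eq:gap}
\E\Gamma(F-G)\ge\frac{7r}{16}.
\end{equation}

\paragraph{The functional uses typical points.}
Consider $y^+$ restricted to a fixed set of $\kappa\le2r$ blocks. Its density at a string $u$ is
\[
\prod_I\frac{2|u_I|}m\le\exp\Big(\frac2m\Big(|u|-\frac{\kappa m}2\Big)\Big).
\]
Its weight is distributed as $\kappa+\Bin(\kappa(m-1),\frac12)$. By Hoeffding's inequality, this weight exceeds $\kappa m/2+r+3m$ with probability at most $e^{-9m/r}\le r^{-9}$. Outside that event the density is at most $e^8$. The same holds for $y^-$ by symmetry.

The restriction $z_{Y_j}$ has density at most $2^8$, since its parity vector is uniform on a translate of $\zeta^{-1}(1)$. It is also independent of the restriction of $y^\pm$ to the other blocks. So each of $y^\pm$ and $y_j^\pm$ has density at most $2^8e^8$, outside a set to which it gives probability at most $r^{-9}$.

Each $x^j$ is uniform on level $j$, and each of the levels $0,\dots,r$ contains an $\Omega(1/r)$ fraction of $\{0,1\}^{r^2}$. The functional $\Gamma$ is a signed sum of values at $8r+4$ points $P_1,P_2,\dots$, with at most $8$ on each level. Summing over the levels, every function $Z:\{0,1\}^{n_0}\to[0,\Lambda]$ satisfies
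\begin{equation}\label{eq:typical}
\sum_i\E Z(P_i)\le O(r)\cdot\|Z\|_1+O(\Lambda r^{-8}).
\end{equation}
Take $Z=|F-G|$ and $\Lambda=2W$. Then~\eqref{eq:gap} gives $7r/16\le O(r)\|F-G\|_1+o(1)$, which proves the lemma. \qed

\begin{remark}\label{rem:hamming}
By~\eqref{eq:window} and Markov's inequality, $\Gamma(F)>0$ with probability at least $7/8$. In that event, every real-valued submodular $G$ differs from $F$ at some $P_i$. Applying~\eqref{eq:typical} to $Z=\one[F\ne G]$ shows that $F$ is $\Omega(1/r)$-far from submodular in Hamming distance. Since $W=O(n_0^2)$, Hamming testing requires $2^{\Omega(\sqrt{n/\log n})}$ queries for some $\epsilon=\Omega(n^{-1/2})$, even when the range consists of $O(n^2)$ consecutive integers.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:hide}}

We may assume that the algorithm is deterministic and never reads an entry twice. Say that entries $(j,v)$ and $(j',v')$ \emph{collide} if $v\oplus(w_j\wedge s)=v'\oplus(w_{j'}\wedge s)$. Fix $s$. In the No distribution, until the algorithm requests an entry that collides with an earlier one, each answer is a fresh bit with mean $2^{-7}$. We can thus couple the two executions so that they agree until the first collision.

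In the Yes execution, the entries read are independent of $s$. Distinct entries of the same table never collide. For $j\ne j'$, a collision prescribes the $r/2$ bits of $s$ on which $w_j$ and $w_{j'}$ differ, so it has probability at most $2^{-r/2}$. A union bound over pairs of entries completes the proof. \qed

\section{Applications}

We now combine Theorem~\ref{thm:general} with bounds on covers. Constant factors in the error are absorbed by rescaling $\epsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\calP$ contain only submodular functions. By Theorem~\ref{thm:structure}(ii), Proposition~\ref{prop:cover} applies with $k=\poly(1/\epsilon)$ and $d=\tilde O(\epsilon^{-\gamma_p})$. The resulting cover has $\log N=2^{\tilde O(\epsilon^{-\gamma_p})}$, and Theorem~\ref{thm:general} gives the estimator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:others}]
Let $\eta=\epsilon^{\max\{1,p/2\}}$. By~\eqref{eq:norms}, error $O(\eta)$ in $\ell_2$ gives error $O(\epsilon)$ in $\ell_p$.

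\emph{Coverage functions.} We use a standard sampling argument; related sparse approximations appear in~\cite{FK14}. The weights of a coverage function $f\in\calF_n$ sum to $f(\one)\le1$, so $f$ is a convex combination of ORs, including the empty OR. The average of $t=\lceil\eta^{-2}\rceil$ independent samples from this combination has expected squared $\ell_2$ error at most $1/t$. Fix a sample with error at most $\eta$. Replace each OR of more than $l=\lceil2\log(1/\eta)\rceil$ variables by the constant $1$, which adds error at most $\eta$. This gives a cover of arity at most $tl$ and size at most $(1+(tl+1)^l)^t$. Both the arity and $\log N$ are $\poly(1/\epsilon)$. The same cover works for additive and unit demand functions.

\emph{XOS functions.} Feldman and Vondr\'ak~\cite{FV15} prove that every XOS function $f\in\calF_n$ is $\eta$-close in $\ell_2$ to a polynomial of degree $d=O(1/\eta)$, and also to a junta on a set $J$ of $2^{O(1/\eta)}$ coordinates. By Parseval's identity, the part of $f_J$ of degree at most $d$ is within $2\eta$ of $f$ and has $\ell_2$ norm at most $1$. Proposition~\ref{prop:cover} gives a cover with $\log N=2^{O(1/\eta^2)}$.

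\emph{Self-bounding functions.} Feldman, Kothari, and Vondr\'ak~\cite{FKV17} prove that every self-bounding $f\in\calF_n$ is $\delta$-close in $\ell_1$ to a polynomial of degree $\tilde O(1/\delta)$ in $2^{\tilde O(1/\delta)}$ variables. Take $\delta=\epsilon^p$. Then~\eqref{eq:norms} and Proposition~\ref{prop:cover} give a cover with $\log N=2^{\tilde O(1/\epsilon^{2p})}$.

In each case Theorem~\ref{thm:general} yields the stated bound.
\end{proof}

We close with subadditivity which, as in~\cite{BB17}, is not required to include monotonicity.

\begin{prop}\label{prop:subadditive}
There is a constant $\epsilon>0$ such that $\epsilon$-testing subadditivity in the $\ell_p$ model requires $\tilde\Omega(n^{1/4})$ queries.
\end{prop}

\begin{proof}
Belovs and Blais~\cite{BeB16} show that for some constant $\epsilon_0>0$, testing whether a Boolean function $h$ on $n-1$ variables is nonincreasing or $\epsilon_0$-far from it in Hamming distance requires $\tilde\Omega(n^{1/4})$ queries. Define $f(0,y)=0$ and $f(1,y)=h(y)$. If $h$ is nonincreasing, then $f$ is subadditive.

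Suppose that $h$ is $\epsilon_0$-far. Take a maximal collection of disjoint pairs $y<y'$ with $h(y)=0$ and $h(y')=1$. Off these pairs, $h$ extends to a nonincreasing function, so there are at least $\epsilon_02^{n-2}$ pairs. A subadditive $g$ satisfies $g(1,y')\le g(1,y)+g(0,y')$, whereas $f$ takes the values $1,0,0$ at these three points. So $|f-g|$ sums to at least $1$ on each triple. The triples are disjoint, and hence $\|f-g\|_p\ge\|f-g\|_1\ge\epsilon_0/4$.
\end{proof}

\end{document}
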